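\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\re}{Re}

\title{Factors and perfect matchings without absorbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a graph has an $H$-factor whenever its copies of $H$ are well distributed, even if each vertex lies in only $n^{\gamma}$ of them for an arbitrarily small constant $\gamma>0$. More generally, we give a deterministic mixing condition which forces a perfect matching in a $k$-uniform hypergraph of any polynomial degree. Such hypergraphs need not contain any small switching structure, and the proof uses none: it shows that a signed matching polynomial does not vanish. The condition covers both the optimal spectral theorem for triangle-factors and, up to a factor $n^{o(1)}$, the threshold in random graphs. It also gives the optimal eigenvalue condition for perfect matchings in hypergraphs of density at least $n^{\gamma-1}$, and parallel classes in uniformly dense Steiner systems of any fixed block size.
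\end{abstract}

\section{Introduction}

Fix a graph $H$ with $k$ vertices. An \emph{$H$-factor} in a graph $G$ is a collection of copies of $H$ whose vertex sets partition $V(G)$. It corresponds to a perfect matching in the $k$-uniform hypergraph, or \emph{$k$-graph}, formed by the vertex sets of all copies of $H$. For dense graphs, the theorems of Corr\'adi and Hajnal \cite{CH}, Hajnal and Szemer\'edi \cite{HS} and K\"uhn and Osthus \cite{KO} tell us which minimum degree forces an $H$-factor.

For sparse graphs there are two separate theories. The first concerns random graphs. Johansson, Kahn and Vu \cite{JKV} showed that $G(n,p)$ acquires a triangle-factor at $p=\Theta(n^{-2/3}\log^{1/3}n)$, and that a random $k$-graph has a perfect matching once its average degree is a large multiple of $\log n$. Their proof, like the later one in \cite{FKNP}, relies on the independence of the edges, and gives no criterion that one could apply to a given graph.

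The second theory is deterministic. A graph is \emph{$(p,\beta)$-bijumbled} if $|e(X,Y)-p|X||Y||\le\beta\sqrt{|X||Y|}$ for all vertex sets $X,Y$. For instance, a $d$-regular graph with second eigenvalue $\lambda$ is $(d/n,\lambda)$-bijumbled. After work of Krivelevich, Sudakov and Szab\'o \cite{KSS} and Allen, B\"ottcher, H\`an, Kohayakawa and Person \cite{ABHKP}, Nenadov \cite{Nen} proved that $\beta\le\eps p^2n/\log n$ and minimum degree $\Omega(pn)$ force a triangle-factor. Morris \cite{Mor} removed the logarithm, and showed that $\beta\le \eps p^{r-1}n$ forces a $K_r$-factor. For triangles these hypotheses can only be met when $p=\Omega(n^{-1/3})$, and a construction of Alon \cite{Alon} shows that at lower densities good edge distribution does not produce even one triangle. So the question with which \cite{Nen} begins, namely which conditions for an $H$-factor can be met by sparse graphs, is left open in most of the range where factors typically exist.

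In that range it is natural to assume that the copies of $H$ themselves are well distributed. This is how one finds almost perfect matchings in hypergraphs \cite{FR}. For perfect matchings, Lenz and Mubayi \cite{LM} treated dense quasirandom $k$-graphs, and H\`an, Han and Morris \cite{HHM} treated moderately sparse ones. These proofs, as well as those in \cite{Nen,Mor}, use absorption. They are built from small gadgets that can be covered in more than one way, such as the copies of $K_4^-$ in \cite{Nen}, and sparse hypergraphs need not have such gadgets. Indeed, in a random $k$-graph of average degree $D$, the expected number of pairs of edge-disjoint matchings of size $s$ with the same vertex set is at most $(CD^2(s/n)^{k-2})^s$, where $C=C(k)$. If $D\le n^{(k-2)/2-\gamma}$, then typically any two matchings with the same vertex set differ in at least $n^{\gamma/k}$ edges. The same density is the limit of the absorbing argument of Ferber and Kwan \cite{FK}.

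We give a deterministic criterion which works at every polynomial degree. For disjoint sets $X_1,\dots,X_k$, let $e(X_1,\dots,X_k)$ be the number of edges with a vertex in each of them. Let $e_2(X)$ be the number of edges with at least two vertices in $X$. Given $D,c,\eps>0$, we call a $k$-graph on $n$ vertices \emph{$(D,c,\eps)$-mixing} if
\begin{enumerate}[(M1)]
\item it has at most $Dn$ edges, and every vertex lies in at least $cD$ of them;
\item $e(X_1,\dots,X_k)\ge cDn^{1-k}|X_1|\cdots|X_k|$ for all disjoint sets $X_1,\dots,X_k$ of size at least $\eps n$;
\item $e_2(X)\le \eps D|X|+D|X|^2/(cn)$ for every set $X$.
\end{enumerate}
Condition (M2) is a one-sided requirement on sets of linear size, which excludes the usual space and parity obstructions. Condition (M3) says that small sets expand. It excludes, for example, a small component whose order is not divisible by $k$. The \emph{codegree} of two distinct vertices is the number of edges containing both.

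\begin{theorem}\label{thm:main}
For all $k\ge2$ and $c,\gamma>0$ there exist $\eps,c'>0$ such that the following holds for all sufficiently large $n\in k\mathbb N$. Every $(D,c,\eps)$-mixing $k$-graph on $n$ vertices with all codegrees at most $Dn^{-\gamma}$ has a perfect matching. In fact it has at least $(c'D)^{n/k}$ of them.

In particular, a graph has an $H$-factor whenever the vertex sets of some family of its copies of $H$ form such a $k$-graph.
\end{theorem}

The count is best possible up to $c'$, since there are at most $(\ee kD)^{n/k}$ ways to choose $n/k$ edges. When $D=\Theta(n^{k-1})$, both (M3) and the codegree condition are automatic, and we recover the perfect matching theorem of Lenz and Mubayi. At the other end, Chernoff's inequality and a union bound show that a random $k$-graph of average degree $n^{\Omega(1)}$ typically satisfies the hypotheses. By a coupling of Heckel \cite{Hec}, so does a family of triangles in $G(n,n^{-2/3+\gamma})$. As far as we know, Theorem \ref{thm:main} is the first pseudorandomness criterion for perfect matchings that applies below the barrier described above.

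The theorem also contains the spectral results for graphs. The existence statement below is the theorem of Morris \cite{Mor}, which includes Nenadov's. Our derivation takes about a page and adds a count.

\begin{corollary}\label{cor:cliques}
For all $r\ge3$ and $c>0$ there exist $\eps,c'>0$ such that, for large $n\in r\mathbb N$ and $p>0$, every $(p,\eps p^{r-1}n)$-bijumbled graph on $n$ vertices with minimum degree at least $cpn$ has at least $\big(c'p^{\binom r2}n^{r-1}\big)^{n/r}$ $K_r$-factors.
\end{corollary}

A $k$-graph is \emph{$(p,\beta)$-jumbled} if, for all vertex sets $A_1,\dots,A_k$, the number of tuples in $A_1\times\dots\times A_k$ that form an edge differs from $p\prod|A_i|$ by at most $\beta\prod|A_i|^{1/2}$. This holds when $p$ is the density and $\beta$ is the second eigenvalue in the sense of Friedman and Wigderson \cite{FW}. H\`an, Han and Morris \cite{HHM} obtained a perfect matching from $\beta\le\eps p^{k/2+1}n^{k/2}$ and a minimum degree condition. We remove the factor $p^{k/2}$.

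\begin{corollary}\label{cor:jumbled}
For all $k\ge3$ and $c,\gamma>0$ there exists $\eps>0$ such that the following holds for large $n\in k\mathbb N$ and $p>0$. A $(p,\beta)$-jumbled $k$-graph on $n$ vertices with minimum degree at least $cpn^{k-1}$ has a perfect matching if either
\begin{enumerate}[(i)]
\item $\beta\le\eps pn^{k/2}$ and $p\ge n^{\gamma-1}$, or
\item $\beta\le pn^{k/2-\gamma}$.
\end{enumerate}
\end{corollary}

An example in Section \ref{sec:cor} shows that (i) is optimal up to the value of $\eps$, and (ii) up to the factor $n^{\gamma}$.

We obtain Theorem \ref{thm:main} from a partite version. A $k$-partite $k$-graph with parts $V_1,\dots,V_k$, each of size $n$, is called $(D,c,\eps)$-mixing if it satisfies (M1)--(M3) with this value of $n$, where (M2) is required only for sets $X_i\subseteq V_i$.

\begin{theorem}\label{thm:partite}
For all $k\ge2$ and $c,\gamma>0$ there exist $\eps,c'>0$ such that, for large $n$, every $(D,c,\eps)$-mixing $k$-partite $k$-graph with parts of size $n$ and all codegrees at most $Dn^{-\gamma}$ has at least $(c'D)^n$ perfect matchings.
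\end{theorem}

In a Steiner system $S(2,k,n)$, and in the $k$-partite $k$-graph defined by $k-2$ mutually orthogonal Latin squares of order $n$, only (M2) needs to be checked.

\begin{corollary}\label{cor:designs}
For all $k\ge3$ and $c>0$ there exists $\eps>0$ such that the following holds for large $n$. If a Steiner system $S(2,k,n)$ with $k\mid n$ satisfies \textup{(M2)} with $D=n$, then it has a parallel class. If $k-2$ mutually orthogonal Latin squares of order $n$ satisfy \textup{(M2)} with $D=n$, then they have a common transversal.
\end{corollary}

For $k=3$, Kwan \cite{Kwan} proved the conclusion for random systems, and Eberhard, Manners and Mrazovi\'c \cite{EMM} counted the transversals of a Latin square asymptotically under a spectral condition.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm and the corresponding operator norm, and $x_+=\max\{x,0\}$, $x_-=(-x)_+$. Throughout we may assume that $c,\gamma\le 1$. The first lemma is a crude form of a result of Bilu and Linial \cite{BL}.

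\begin{lemma}\label{lem:norm}
For all $C,\eps>0$ there exists $\alpha>0$ with the following property. Let $A$ be a complex square matrix in which the absolute values in each row and each column sum to at most $C$. Suppose that $|x^{\top}Ay|\le\alpha|X|$ whenever $x,y$ are supported in a set $X$ and have entries of modulus at most $1$. Then $\|A\|\le\eps$.
\end{lemma}

\begin{proof}
Let $x,y$ be unit vectors and let $\ell\in\mathbb N$. Let $x^{(i)}$ consist of the entries of $x$ with modulus in $[2^i,2^{i+1})$, and define $y^{(j)}$ likewise. If $u$ is in the support of $x^{(i)}$, $v$ is in the support of $y^{(j)}$ and $|i-j|>\ell$, then $|x_uy_v|\le2^{-\ell}(|x_u|^2+|y_v|^2)$. Such pairs contribute at most $2^{1-\ell}C$ to $|x^\top Ay|$. If $|i-j|\le\ell$, the hypothesis gives
\[
|(x^{(i)})^\top Ay^{(j)}|\le\alpha2^{i+j+2}\big(4^{-i}\|x^{(i)}\|^2+4^{-j}\|y^{(j)}\|^2\big)\le\alpha2^{\ell+2}\big(\|x^{(i)}\|^2+\|y^{(j)}\|^2\big).
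\]
Hence $\|A\|\le2^{1-\ell}C+\alpha(2\ell+1)2^{\ell+3}$. Choose $\ell$ large and then $\alpha$ small.
\end{proof}

The rest of the section produces a fractional perfect matching which is close to the uniform one. Let $V=V_1\cup\dots\cup V_k$ have parts of size $n$. A \emph{weighting} is a real function $T$ on $V_1\times\dots\times V_k$, whose elements we call edges and regard as $k$-sets. We write $d_T(v)$ for the total weight of the edges containing $v$, $T(X_1,\dots,X_k)$ for the weight of the \emph{box} $X_1\times\dots\times X_k$, and $T^{(2)}(X)$ for the weight of the edges with at least two vertices in $X$. Let $\|T\|_\square$ be the maximum of $|T(X_1,\dots,X_k)|$ over all boxes. Let $J$ be the constant weighting $n^{1-k}$, so that $d_J\equiv1$.

We call a weighting $W\ge0$ \emph{$(K,\eps)$-admissible} if
\begin{enumerate}[(W1)]
\item its total weight is at most $Kn$, and $d_W(v)\ge1$ for all $v$;
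\item $W(X_1,\dots,X_k)\ge J(X_1,\dots,X_k)$ whenever all $|X_i|\ge\eps n$;
\item $W^{(2)}(X)\le\eps|X|+K|X|^2/n$ for all $X\subseteq V$.
\end{enumerate}
The next proof follows the duality approach to dense model theorems \cite{Gow,RTTV}.

\begin{lemma}\label{lem:model}
For all $k,K,\nu$ there exists $\eps>0$ such that for every $(K,\eps)$-admissible $W$ there is a weighting $0\le T\le W$ with $\|T-J\|_\square\le\nu n$.
\end{lemma}

\begin{proof}
Let $f$ be a convex combination of functions $\pm\one_B$, where $B$ ranges over boxes. The minimum of $\langle J-T,f\rangle$ over $0\le T\le W$ equals $\langle J,f\rangle-\langle W,f_+\rangle$. By the minimax theorem, it suffices to show that this is at most $\nu n$ for every such $f$.

Sample $m$ signed boxes independently according to the coefficients of $f$, and let $g$ be their average. Then $\EE|f(e)-g(e)|\le m^{-1/2}$ for every edge $e$, so some outcome satisfies $\langle J+W,|f-g|\rangle\le(K+1)nm^{-1/2}$. The sampled boxes split each part into at most $2^m$ atoms, and $g$ is constant on products of atoms. The edges meeting an atom of size less than $\eps n$ have $J$-weight at most $k2^m\eps n$. Applying (W2) to all other products gives $\langle J-W,g_+\rangle\le k2^m\eps n$. Thus
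\[
\langle J,f\rangle-\langle W,f_+\rangle\le\big((K+1)m^{-1/2}+k2^m\eps\big)n.
\]
Choose $m$ large and then $\eps$ small.
\end{proof}

\begin{lemma}\label{lem:degrees}
For all $k,K$ and $\eta\in(0,1]$ there exist $K',\eps>0$ such that the following holds. If $W$ is $(K,\eps)$-admissible and $b\in[\eta,1]^V$ has the same sum on every part, then there is a weighting $0\le T\le K'W$ with $d_T(v)=b_v$ for all $v$.
\end{lemma}

\begin{proof}
Let $\theta>0$ be small in terms of $k,K,\eta$, and set $\eps=\theta$ and $K'=4+\theta^{-k}$. For $y\in\mathbb R^V$ write $y(e)=\sum_{v\in e}y_v$ and $\Sigma(y)=\sum_eW(e)y(e)_+$. By the separation theorem it suffices to prove that $\sum_vb_vy_v\le K'\Sigma(y)$ for every $y$.

Neither side changes if we add constants $c_i$ with $\sum_i c_i=0$ to $y$ on the parts $V_i$. We may therefore assume that the $\lceil\theta n\rceil$-th largest value of $y$ is the same number $q$ on every part. Applying (W2) to the top $\lceil\theta n\rceil$ vertices of each part gives $\Sigma(y)\ge\theta^kn\cdot kq_+$, so $q_+\sum_vb_v\le\theta^{-k}\Sigma(y)$. Put $y'=y-q_+\one$. As $\Sigma(y')\le\Sigma(y)$, it remains to show that $\sum_vb_vy'_v\le4\Sigma(y')$.

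For $s>0$ let $X_s=\{v:y'_v>s\}$ and $Y_s=\{v:y'_v<-s/(2k)\}$, and let $\omega(s)$ be the $W$-weight of the edges with $y'(e)>s/2$. Note that $|X_s|\le k\theta n$. We claim that
\begin{equation}\label{eq:level}
|X_s|\le\tfrac{\eta}{2k}|Y_s|+2\omega(s).
\end{equation}
We may assume that $|Y_s|\le2k|X_s|/\eta$. Then $U=X_s\cup Y_s$ has size at most $3k|X_s|/\eta\le3k^2\theta n/\eta$, and (W3) gives $kW^{(2)}(U)\le|X_s|/2$ because $\theta$ is small. By (W1), the edges which meet $X_s$ and have only one vertex in $U$ have weight at least $|X_s|/2$. Each of them has $y'(e)>s/2$, which proves \eqref{eq:level}.

Integrating \eqref{eq:level} over $s>0$ gives $\sum_v(y'_v)_+\le\eta\sum_v(y'_v)_-+4\Sigma(y')$. Since $\eta\le b_v\le1$, we are done.
\end{proof}

We call a weighting $T\ge0$ \emph{$\alpha$-flat} if $d_T\equiv1$, $\|T-J\|_\square\le\alpha^3n$, and $T^{(2)}(X)\le\alpha|X|$ whenever $|X|\le\alpha^2n$.

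\begin{lemma}\label{lem:flat}
For all $k,K$ and all sufficiently small $\alpha>0$ there exist $K'',\eps>0$ such that for every $(K,\eps)$-admissible $W$ there is an $\alpha$-flat weighting $T\le K''W$.
\end{lemma}

\begin{proof}
Let $\eta=\alpha^3/10$ and take $K'$ from Lemma \ref{lem:degrees}. Choose $\nu$ small in terms of all these constants, and then $\eps$ smaller still. Lemma \ref{lem:model} gives $0\le T_1\le W$ with $\|T_1-J\|_\square\le\nu n$. The set $B$ of vertices with $|d_{T_1}(v)-1|>\eta$ has size at most $2k\nu n/\eta$, and the edges meeting $B$ have $T_1$-weight at most $|B|+k\nu n\le3k\nu n/\eta$.

Let $T_2$ be zero on these edges and equal to $(1-2\eta)T_1$ elsewhere, and put $b_v=1-d_{T_2}(v)$. Then $b\in[\eta,1]^V$, and $b$ has the same sum on every part. If $b_v>4\eta$, then either $v\in B$ or the edges through $v$ which meet $B$ have $T_1$-weight more than $\eta$. So the set $B'$ of such vertices has size at most $5k^2\nu n/\eta^2$.

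Lemma \ref{lem:degrees} gives $0\le T_3\le K'W$ with degrees $b$. Set $T=T_2+T_3$, so that $d_T\equiv1$ and $T\le(K'+1)W$. The non-negative weightings $T_1-T_2$ and $T_3$ have total weights at most $3\eta n$ and $5\eta n$, respectively. Hence $\|T-J\|_\square\le9\eta n\le\alpha^3n$. Finally, if $|X|\le\alpha^2n$ then
\begin{align*}
T^{(2)}(X)&\le W^{(2)}(X)+4\eta|X|+K'W^{(2)}(X\cap B')\\
&\le\big(\eps+K\alpha^2+4\eta+K'\eps+K'K|B'|/n\big)|X|\le\alpha|X|.\qedhere
\end{align*}
\end{proof}

\section{The main building block: signed matching polynomials}\label{sec:zero}

In this section $V$ is any set of $N$ vertices, and each $k$-subset $e\subseteq V$ has a complex weight $w_e$. For $U\subseteq V$ let
\[
Z(U)=\sum_M\prod_{e\in M}w_e,
\]
where $M$ ranges over all matchings inside $U$, including the empty one. For $z\in\mathbb C^V$ and $S\subseteq V$ write $z^S=\prod_{v\in S}z_v$, and let $F(z)=\sum_ew_ez^e$.

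\begin{theorem}\label{thm:zero}
For all $k\ge2$ and $A,\gamma>0$ there exists $\eps>0$ such that the following holds for large $N$. Suppose that
\begin{enumerate}[\upshape(Z1)]
\item $\sum_{e\ni v}w_e=0$ and $\sum_{e\ni v}|w_e|\le A$ for every $v$;
\item $\sum_{e\ni u,v}|w_e|\le\delta:=N^{-\gamma}$ for all distinct $u,v$;
\item the Hessian matrix satisfies $\|\nabla^2F(z)\|\le\eps$ whenever $\max_v|z_v|\le6$.
\end{enumerate}
Then $Z(V)\ne0$.
\end{theorem}

The usual induction on $U$ for such statements requires $A$ to be small, whereas we need it to be large. Instead we encode all the values $Z(U)$ in one linear functional on polynomials, and find an operator which preserves this functional and drives every polynomial to a constant. That convergence of a Markov chain with complex weights can rule out zeros was shown, in a different setting, by Liu, Wang, Yin and Yu \cite{LWYY}. The idea of simulating complex weights by a genuine random process in complex variables goes back to the complex Langevin method \cite{Par}; see \cite{SW} for related maximum principles.

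Let $a_v=\partial_vF$, which does not depend on $z_v$. Any polynomial $h\in\mathbb C[z_v:v\in V]$ can be written as $h=h_0+z_vh_1+z_v^2h_2$, where $h_0,h_1$ do not involve $z_v$. Define
\[
\cG_vh=h_0+(1-z_va_v)h_1-h\qquad\text{and}\qquad\cG=\sum_{v\in V}\cG_v .
\]
Let $\Lambda$ be the linear functional with $\Lambda(z^S)=Z(V\setminus S)$ for $S\subseteq V$ which vanishes on all monomials that are not square-free.

\begin{lemma}\label{lem:invariant}
We have $\Lambda(\cG h)=0$ for every polynomial $h$.
\end{lemma}

\begin{proof}
Since $\cG_vh=(1-z_v-z_va_v)h_1-z_v^2h_2$, it suffices to check that $\Lambda((1-z_v-z_va_v)z^S)=0$ when $v\notin S$. Writing $U=V\setminus S$, this is the identity
\[
Z(U)=Z(U\setminus\{v\})+\sum_{v\in e\subseteq U}w_eZ(U\setminus e).\qedhere
\]
\end{proof}

We study $\cG$ on the torus $\TT=\{z:|z_v|=4\text{ for all }v\}$. Let $\EE$ denote the average over a uniformly random $\zeta$ with $|\zeta|=4$, and let $z^{v\to\zeta}$ be $z$ with its $v$-th coordinate replaced by $\zeta$. For $z\in\TT$ define the real number
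\[
\rho_v=\rho_v(z,\zeta)=1+2\re\frac{1-z_va_v(z)}{\zeta}.
\]
Then $\EE\rho_v=1$, $\EE[\rho_v\zeta]=1-z_va_v$ and $\EE[\rho_v\zeta^j]=0$ for $j\ge2$. Consequently
\begin{equation}\label{eq:kernel}
\cG_vh(z)=\EE\big[\rho_v\,h(z^{v\to\zeta})\big]-h(z).
\end{equation}
We call $v$ \emph{good} at $z$ if $|a_v(z)|\le1/8$, and \emph{bad} otherwise. If $v$ is good then $\rho_v\ge1/4$, so $\cG_v$ simply resamples $z_v$ from a probability distribution. If $v$ is bad then $\rho_v$ may be negative, but $|a_v|$ and $|\rho_v|$ are still bounded in terms of $k$ and $A$.

The next lemma gives a weight function whose expected decrease pays for the bad vertices. For a real continuous function $\Psi$ on $\TT$ write $\Psi_v^*(z)=\max_{|\zeta|=4}\Psi(z^{v\to\zeta})$.

\begin{lemma}\label{lem:lyapunov}
Let $C_0>0$. If \textup{(Z1)--(Z3)} hold, with $\eps$ small and $N$ large in terms of $k,A,\gamma,C_0$, then there is a continuous function $\Psi:\TT\to[1,\infty)$ such that for every $z\in\TT$,
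\begin{equation}\label{eq:lyapunov}
\sum_{v\in V}\EE\big[\rho_v\,(\Psi(z^{v\to\zeta})-\Psi(z))\big]+C_0\sum_{v\text{ bad}}\Psi^*_v(z)\le\tfrac14\Psi(z).
\end{equation}
\end{lemma}

\begin{proof}
Fix an even integer $L\ge8/\gamma$. In this proof, $C$ and the constants in $O(\cdot)$ depend only on $k,A,L$.

Put $\xi=z-\one$. By (Z1) we have $a_v(\one)=0$, so $a_v=\sum_{j=1}^{k-1}q_{v,j}$, where $q_{v,j}$ is homogeneous of degree $j$ in $\xi$ and affine in each variable. Explicitly,
\[
q_{v,j}(z)=\frac1{2\pi}\int_0^{2\pi}a_v(\one+\ee^{\mathrm{i}t}\xi)\,\ee^{-\mathrm{i}jt}\,dt,
\]
and for $z\in\TT$ all coordinates of $\one+\ee^{\mathrm{i}t}\xi$ have modulus at most $6$. Index these polynomials by $i=(v,j)$, and let $Q=(Q_{iu})$ be the matrix with $Q_{iu}=\partial_uq_i(z)$. From the integral formula and (Z1)--(Z3) we obtain, on $\TT$,
\begin{equation}\label{eq:Q}
|q_i|\le C,\qquad|Q_{iu}|\le C\delta,\qquad\sum_u|Q_{iu}|\le C,\qquad\sum_i|Q_{iu}|\le C,\qquad\|Q\|\le C\eps.
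\end{equation}
Define $\Phi=\sum_i|q_i|^L$. Then $\sum_v|a_v|^L\le C\Phi$, and in particular there are at most $C\Phi$ bad vertices.

Replacing $z_u$ by $\zeta$ changes $q_i$ by exactly $Q_{iu}(\zeta-z_u)$. So Taylor's theorem gives
\[
\Delta_u:=\Phi(z^{u\to\zeta})-\Phi(z)=\re\big(s_u(\zeta-z_u)\big)+O(t_u),
\]
where
\[
r_i=L|q_i|^{L-2}\,\overline{q_i},\qquad s_u=\sum_ir_iQ_{iu},\qquad t_u=\sum_i\big(|q_i|^{L-2}+\delta^{L-2}\big)|Q_{iu}|^2.
\]
By \eqref{eq:Q} we have $|s_u|,t_u\le C$ and $\sum_u|s_u|^2\le C\eps^2\|r\|^2\le C\eps^2\Phi$. Distinguishing whether or not $|q_i|\ge\delta^{1/4}$ shows that $\delta|q_i|^{L-2}\le\delta^{1/2}|q_i|^L+\delta^{L/4}$. As $\sum_u|Q_{iu}|^2\le C\delta$ and $\delta^{L/4}\le N^{-2}$, it follows that
\[
\sum_ut_u\le C\delta^{1/2}\Phi+C/N.
\]
Thus $\Delta_u^*=\max_\zeta|\Delta_u|$ satisfies
\begin{equation}\label{eq:jumps}
\Delta^*_u\le C\qquad\text{and}\qquad\sum_u(\Delta^*_u)^2\le C(\eps^2+\delta^{1/2})\Phi+C/N.
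\end{equation}

We now estimate the drift of $\Phi$. Since $\rho_u$ is real and $\EE[\rho_u(\zeta-z_u)]=-\xi_u-z_ua_u$,
\[
\sum_u\EE[\rho_u\Delta_u]=-\re\sum_us_u\xi_u-\re\sum_us_uz_ua_u+O\Big(\sum_ut_u\Big).
\]
Euler's identity for homogeneous polynomials gives $\sum_us_u\xi_u=L\sum_{v,j}j|q_{v,j}|^L\ge2\Phi$. For the second sum, we interpolate between the operator norms of $Q$ on $\ell^2$ and on $\ell^\infty$. By \eqref{eq:Q} and the Riesz--Thorin theorem, $\|Q\|_{\ell^L\to\ell^L}\le C\eps^{2/L}$. H\"older's inequality then yields
\[
\Big|\sum_us_uz_ua_u\Big|\le4\,\|r\|_{L/(L-1)}\,\|Q\|_{\ell^L\to\ell^L}\,\|a\|_L\le C\eps^{2/L}\Phi.
\]
So, for small $\eps$ and large $N$,
\begin{equation}\label{eq:drift}
\sum_u\EE[\rho_u\Delta_u]\le-\Phi+C/N.
\end{equation}

Set $\Psi=\ee^{\theta\Phi}$, with $\theta$ to be chosen, and let $C_\theta$ denote constants which may also depend on $\theta$ and $C_0$. As $\Delta_u$ is bounded, we have $|\ee^{\theta\Delta_u}-1-\theta\Delta_u|\le C_\theta(\Delta_u^*)^2$ and $\ee^{\theta\Delta_u}\le2+C_\theta(\Delta^*_u)^2$. By \eqref{eq:jumps}, \eqref{eq:drift} and the bound on the number of bad vertices, the left side of \eqref{eq:lyapunov} divided by $\Psi(z)$ is at most
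\[
\big(-\theta+2C_0C+C_\theta(\eps^2+\delta^{1/2})\big)\Phi+C_\theta/N.
\]
Take $\theta=2C_0C+1$. For small $\eps$ and large $N$, this expression is at most $1/4$.
\end{proof}

\begin{lemma}\label{lem:contract}
Suppose that \textup{(Z1)--(Z3)} hold, with $\eps$ small and $N$ large in terms of $k,A,\gamma$. Then there exist a continuous function $\Psi:\TT\to[1,\infty)$ and $\tau\in(0,1)$ such that, for every polynomial $h$,
\[
\|\nabla h\|^2\le\Psi\ \text{ on }\TT\qquad\Longrightarrow\qquad\|\nabla(h+\tau\cG h)\|^2\le(1-\tau/4)\Psi\ \text{ on }\TT.
\]
\end{lemma}

\begin{proof}
Take $\Psi$ from Lemma \ref{lem:lyapunov}, for a sufficiently large constant $C_0=C_0(k,A)$. Fix $z\in\TT$; functions without an argument are evaluated at $z$. Write $g=\nabla h$, and let $g^{-v}$ be $g$ with its $v$-th coordinate deleted. Let $y_v=\EE\,g_v(z^{v\to\zeta})$, which is the value of the coefficient $h_1$ in the definition of $\cG_v$. Differentiating that definition gives
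\begin{equation}\label{eq:commute}
\partial_v\cG_vh=-g_v-a_vy_v,\qquad\partial_u\cG_vh=\cG_vg_u-(\partial_u\partial_vF)z_vy_v\quad(u\ne v).
\end{equation}
Using \eqref{eq:kernel} and $\partial_v^2F=0$, we obtain
\begin{equation}\label{eq:split}
2\re\langle g,\nabla\cG h\rangle=\sum_vS_v-2\re\big\langle g,\nabla^2F\cdot(z_vy_v)_{v\in V}\big\rangle,
\end{equation}
where
\[
S_v=2\re\EE\big[\rho_v\langle g^{-v},g^{-v}(z^{v\to\zeta})\rangle\big]-2\|g\|^2-2\re(\overline{g_v}\,a_vy_v).
\]

Suppose that $v$ is good. Then $\rho_v\ge1/4$, so the first term of $S_v$ is at most
\[
\|g^{-v}\|^2+\EE\big[\rho_v\|g^{-v}(z^{v\to\zeta})\|^2\big]\le\|g\|^2-|g_v|^2+\EE\big[\rho_v\Psi(z^{v\to\zeta})\big]-\tfrac14|y_v|^2.
\]
Here we used the hypothesis on $h$ and the inequality $\EE|g_v(z^{v\to\zeta})|^2\ge|y_v|^2$. The last term of $S_v$ is at most $(|g_v|^2+|y_v|^2)/8$. Therefore
\begin{equation}\label{eq:Sv}
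S_v\le\EE\big[\rho_v\Psi(z^{v\to\zeta})\big]-\|g\|^2-\tfrac78|g_v|^2-\tfrac18|y_v|^2.
\end{equation}
If $v$ is bad, each term on either side of \eqref{eq:Sv} is bounded in absolute value by $\Psi_v^*$ times a constant depending only on $k$ and $A$. So \eqref{eq:Sv} still holds after we add $C_0\Psi^*_v$ to its right side.

By (Z3), the last term of \eqref{eq:split} is at most $8\eps\|g\|\|y\|\le(\|g\|^2+\|y\|^2)/8$. Summing over $v$ and applying \eqref{eq:lyapunov}, we get
\[
2\re\langle g,\nabla\cG h\rangle\le\tfrac14\Psi+N(\Psi-\|g\|^2)-\tfrac34\|g\|^2\le-\tfrac12\Psi+(N+1)(\Psi-\|g\|^2).
\]
Moreover, \eqref{eq:kernel} and \eqref{eq:commute} show that $\|\nabla\cG h\|^2\le C_1$ on $\TT$, where $C_1>0$ may depend on $N$ and $\Psi$ but not on $h$. If $\tau\le\min\{1/(N+1),1/(4C_1)\}$, then
\[
\|g+\tau\nabla\cG h\|^2\le\|g\|^2+\tau(N+1)(\Psi-\|g\|^2)-\tfrac\tau2\Psi+\tau^2C_1\le(1-\tau/4)\Psi.\qedhere
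\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Let $h^{(0)}=z^V$ and $h^{(t+1)}=h^{(t)}+\tau\cG h^{(t)}$. By Lemma \ref{lem:invariant}, $\Lambda(h^{(t)})=\Lambda(z^V)=Z(\emptyset)=1$ for all $t$. By Lemma \ref{lem:contract} and rescaling, $\nabla h^{(t)}\to0$ uniformly on $\TT$ as $t\to\infty$. Cauchy's formula shows that, for every non-empty $S\subseteq V$, the coefficient of $z^S$ in $h^{(t)}$ tends to zero. There are finitely many such $S$, so
\[
1=\Lambda(h^{(t)})=Z(V)\,h^{(t)}(0)+o(1)\qquad(t\to\infty).
\]
This is impossible if $Z(V)=0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:partite}}\label{sec:proof}

We return to the partite setting of Section \ref{sec:prelim}. For a weighting $T$, let $\per T$ be the sum of $\prod_{e\in M}T(e)$ over all perfect matchings $M$. Lemma \ref{lem:flat} gives a flat weighting $T$ supported on our hypergraph, and we want to show that $\per T>0$. We write $T=J+w$ and expand around $J$. This expresses $\per T$ as an average of values of the matching polynomial of $w$, mostly at points near $1$. Theorem \ref{thm:zero} shows that this polynomial has no zeros in a large disc, which is enough to make the average positive.

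An expansion around the complete hypergraph, with the same coefficients as below, appears in \cite{EMM}, and integral formulas of this kind for matchings are classical \cite{God}. Barvinok \cite{Bar} proved non-vanishing for permanents of arrays whose entries are all close to $1$. The point here is that almost all entries of $T$ may be zero.

\begin{lemma}\label{lem:per}
For all $k\ge2$, $\gamma>0$ and $\eta\in(0,1/2]$, the following holds for all sufficiently small $\alpha>0$ and large $n$. If $T$ is $\alpha$-flat and $\sum_{e\ni u,v}T(e)\le n^{-\gamma}$ for all distinct $u,v$, then
\[
\per T\ge\big((1-\eta)\ee^{1-k}\big)^n.
\]
\end{lemma}

\begin{proof}
Let $w=T-J$ and $R=8\ee^{k-1}/\eta$, and put
\[
P(x)=\sum_Mx^{|M|}\prod_{e\in M}w(e)=\sum_{m=0}^nP_mx^m,
\]
where $M$ ranges over all matchings.

We first show that $P(x)\ne0$ for all complex $x$ with $|x|\le R$. We apply Theorem \ref{thm:zero} with $N=kn$ to the weights $xw$, extended by zero to the remaining $k$-sets. Condition (Z1) holds with $A=2R$. Condition (Z2) holds with $\gamma/2$ in place of $\gamma$, since $R(n^{-\gamma}+1/n)\le N^{-\gamma/2}$.

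To check (Z3), let $F(z)=\sum_ew(e)z^e$ and $\max_v|z_v|\le6$, and let $C$ denote constants depending only on $k$. The absolute row and column sums of $\nabla^2F(z)$ are at most $C$. Suppose that $f,g$ are supported in $X$ and have entries of modulus at most $1$. If $|X|\le\alpha^2n$, then
\[
|f^\top\nabla^2F(z)g|\le C\big(T^{(2)}(X)+J^{(2)}(X)\big)\le C\alpha|X|.
\]
Suppose instead that $|X|>\alpha^2n$. The number $f^\top\nabla^2F(z)g$ is a sum of $k(k-1)$ evaluations of the multilinear form $w$ at vectors with entries of modulus at most $6$. Each such vector is a linear combination of indicator vectors, with coefficients of total modulus at most $24$. Hence
\[
|f^\top\nabla^2F(z)g|\le C\|w\|_\square\le C\alpha^3n\le C\alpha|X|.
\]
By Lemma \ref{lem:norm}, $R\|\nabla^2F(z)\|$ is as small as we wish once $\alpha$ is small. So Theorem \ref{thm:zero} applies.

Thus $P(x)=\prod_j(1-x/x_j)$, with at most $n$ factors and all $|x_j|>R$. As $P$ has real coefficients, it is positive on $[0,R]$. Moreover,
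\begin{equation}\label{eq:P}
P(x)\ge(1-2/R)^n\quad(0\le x\le2),\qquad\quad|P(x)|\le(2x/R)^n\quad(x\ge R).
\end{equation}

Now expand $\per(J+w)$ according to the matching on which we select the factor $w$. A matching of size $m$ extends to a perfect matching in $((n-m)!)^{k-1}$ ways, so
\[
\per T=\sum_{m=0}^nP_m\Big(\frac{(n-m)!}{n^{n-m}}\Big)^{k-1}=\Big(\frac{n!}{n^n}\Big)^{k-1}\sum_{m=0}^nP_m\Big(\frac{n^m(n-m)!}{n!}\Big)^{k-1}.
\]
Let $\Gamma_1,\dots,\Gamma_{k-1}$ be independent random variables with density $t^n\ee^{-t}/n!$ on $(0,\infty)$, and let $Y=\prod_i(n/\Gamma_i)$. Since $\EE\,\Gamma_i^{-m}=(n-m)!/n!$ for $m\le n$, the last sum equals $\EE\,P(Y)$. We have $\EE\,Y^n=(n^n/n!)^{k-1}\le\ee^{(k-1)n}$, and $\Pr[Y\le2]\ge1/2$ for large $n$ by Chebyshev's inequality. Therefore \eqref{eq:P} gives
\[
\EE\,P(Y)\ge\tfrac12(1-2/R)^n-(2\ee^{k-1}/R)^n\ge(1-\eta)^n.
\]
The lemma follows from $n!/n^n\ge\ee^{-n}$.
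\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partite}]
Let $\cH$ be the given hypergraph. The weighting $W=\one_{\cH}/(cD)$ is $(c^{-2},\eps/c)$-admissible. Choose $\alpha$ small enough for Lemma \ref{lem:flat} with $K=c^{-2}$, and for Lemma \ref{lem:per} with parameters $\gamma/2$ and $\eta=1/2$. If $\eps$ is small, Lemma \ref{lem:flat} gives an $\alpha$-flat weighting $T\le K''W$. The edges containing any given pair have $T$-weight at most $K''n^{-\gamma}/c\le n^{-\gamma/2}$, so $\per T\ge(\ee^{1-k}/2)^n$. Only perfect matchings of $\cH$ contribute to $\per T$, and each contributes at most $(K''/(cD))^n$. The theorem follows with $c'=c\,\ee^{1-k}/(2K'')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assign the vertices independently and uniformly to $k$ parts, and keep the edges that meet every part. Fix a vertex $v$ of degree $d(v)$ and condition on its part. In expectation it keeps $k!k^{-k}d(v)\ge2k^{-k}d(v)$ edges. Moving another vertex $u$ changes this number by at most the codegree of $u$ and $v$, and the squares of these codegrees sum to at most $kDn^{-\gamma}d(v)$. By McDiarmid's inequality and $d(v)\ge cD$, the probability that $v$ keeps fewer than $k^{-k}d(v)$ edges is $\exp(-\Omega(n^\gamma))$.

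The parts have equal sizes with probability at least $(n+1)^{-k}$. So there is an equipartition in which every vertex keeps at least $k^{-k}cD$ edges. The resulting $k$-partite $k$-graph has parts of size $n/k$, is $(kD,ck^{-k-1},k\eps)$-mixing, and has codegrees at most $kD(n/k)^{-\gamma}$. Now apply Theorem \ref{thm:partite}.
\end{proof}

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:cliques}]
Let $G$ be the graph, $\beta=\eps p^{r-1}n$ and $D_0=p^{\binom r2}n^{r-1}=\prod_{l=1}^{r-1}p^ln$. Implicit constants depend only on $r$ and $c$. We have $p^{r-1}n\ge n^{1/3}$. This is clear if $p>1/2$. Otherwise, applying bijumbledness to a vertex and its neighbourhood gives $\beta\ge\sqrt{cpn}/2$, whence $p^{r-1}n\ge\sqrt{pn}$ and $p\ge n^{-1/3}$. Bijumbledness also gives the following directly.
\begin{itemize}
\item[$(*)$] If $0<|U|\le u$, then at most $\beta^2/(p^2u)$ vertices have more than $2pu$ neighbours in $U$, and at most $4\beta^2/(p^2|U|)$ vertices have fewer than $p|U|/2$.
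\end{itemize}
In particular, the set $B$ of vertices of degree more than $2pn$ has size at most $\eps^2p^{r-1}n$. Obtain $G'$ by deleting all edges that meet $B$, except for $\lceil pn\rceil$ edges from each vertex of $B$ to the complement of $B$. All degrees in $G'$ lie between $cpn/2$ and $2pn$.

Let $N(S)$ denote the common neighbourhood of $S$ in $G'$. Call a clique $S$ of $G'$ \emph{thin} if $|N(S')|\le(2p)^{|S'|}n$ for all $S'\subseteq S$. Single vertices are thin. Let $\cH$ consist of the $r$-cliques of $G'$ that contain a thin $(r-1)$-clique.

\emph{Upper bounds.} Choosing vertices one at a time shows that $\cH$ has $O(D_0n)$ edges. Likewise, a given pair lies in $O(D_0/(pn))$ edges with both of its vertices in a thin $(r-1)$-clique, and in $O(D_0/(p^{r-1}n))$ other edges. So all codegrees are $O(D_0n^{-1/3})$.

Fix a set $X$. For $1\le j\le r-1$, let $\sigma_j$ be the sum of $|N(S)\cap X|$ over all ordered thin $j$-cliques $S$ whose first vertex is in $X$. Then $\sigma_1\le e_G(X,X)\le(\eps+|X|/n)|X|pn$. For $j\le r-2$, summing over the same cliques $S$ as in $\sigma_j$,
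\begin{align*}
\sigma_{j+1}\le\sum_Se_G\big(N(S),N(S)\cap X\big)&\le\sum_S\big(p|N(S)||N(S)\cap X|+\beta|N(S)|\big)\\
&=O\Big(p^{j+1}n\,\sigma_j+\eps|X|\prod_{l=1}^{j+1}p^ln\Big).
\end{align*}
By induction, $\sigma_{r-1}=O((\eps+|X|/n)|X|D_0)$. Distinguishing the same two cases as for codegrees, we get
\[
e_2(X)\le O\big(\sigma_1D_0/(pn)\big)+\sigma_{r-1}=O\big((\eps+|X|/n)|X|D_0\big).
\]

\emph{Lower bounds.} Let $j\in\{0,1\}$ and $S=\{v_1,\dots,v_j\}$, and let $U_{j+1},\dots,U_r\subseteq N(S)$ have size at least $\sqrt\eps\,p^jn$. We choose $v_i\in U_i$ in order. For each $l\le r-1$ we ensure that $\{v_1,\dots,v_l\}$ is a thin clique, and that for every $i>l$ the candidate set $U_i\cap N(\{v_1,\dots,v_l\})$ has size at least $(p/4)^{l-j}|U_i|$.

When we choose $v_{l+1}$ with $l\le r-2$, every candidate set has size $\Omega(\sqrt\eps\,p^{r-2}n)$. We exclude the vertices which lie in $B$, which would destroy thinness, or which have fewer than $p|U|/2$ neighbours in $G$ in some later candidate set $U$. By $(*)$ this excludes $O(\eps^{3/2}p^{r-2}n)$ vertices, which is less than half of the candidates. Any other choice has at least $p|U|/2-|B|\ge p|U|/4$ neighbours in $G'$ in each such $U$, as required. The last vertex $v_r$ can be any of its candidates.

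This produces $\Omega\big(p^{\binom{r-j}2}\prod_{i>j}|U_i|\big)$ ordered edges of $\cH$. The case $j=0$ gives (M2). The case $j=1$, with all $U_i=N(S)$, shows that every vertex has degree $\Omega(D_0)$. Hence $\cH$ is $(D,c_1,\sqrt\eps)$-mixing for some $D=\Theta(D_0)$ and $c_1=c_1(r,c)>0$, and Theorem \ref{thm:main} applies with $\gamma=1/4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jumbled}]
Let $D=pn^{k-1}$ and let $V$ be the vertex set. In both cases $\beta\le\eps pn^{k/2}$. Taking all $A_i=V$ gives the bound on the number of edges in (M1). Disjoint sets $X_i$ of size at least $(2\eps)^{2/k}n$ satisfy $e(X_1,\dots,X_k)\ge\frac p2\prod|X_i|$, which gives (M2). Taking the sets $X,X,V,\dots,V$ gives $e_2(X)\le D|X|^2/n+\eps D|X|$. In case (i), every codegree is at most $n^{k-2}\le Dn^{-\gamma}$. In case (ii), taking the sets $\{u\},\{v\},V,\dots,V$ bounds the codegree by $D/n+Dn^{-\gamma}$. So Theorem \ref{thm:main} applies.
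\end{proof}

To see that the order $pn^{k/2}$ is right, let $pn\ge2k$, and fix $I,S\subseteq\mathbb Z_n$ of sizes $\lfloor pn\rfloor$ and $\lfloor n/(2k)\rfloor$. Take as edges the $k$-subsets of $\mathbb Z_n$ which meet $S$ and whose sum lies in $I$. This $k$-graph has minimum degree $\Omega(pn^{k-1})$ and no perfect matching. Given sets $A_1,\dots,A_k$, put $\Pi=\prod|A_i|$. Choosing the vertex in the largest set last shows that at most $pn\,\Pi^{1-1/k}$ tuples form an edge. Both this number and $p\Pi$ are at most $pn^{k/2}\Pi^{1/2}$, so the $k$-graph is $(p,pn^{k/2})$-jumbled.

\begin{proof}[Proof of Corollary \ref{cor:designs}]
In both cases there are at most $n^2$ edges, all degrees are at least $n/k$, and all codegrees are at most $1$. In particular $e_2(X)\le|X|^2$. So (M1) and (M3) hold with $D=n$ and $\min\{c,1/k\}$ in place of $c$. Apply Theorem \ref{thm:main} or Theorem \ref{thm:partite} with $\gamma=1$.
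\end{proof}

\section{Concluding remarks}

\begin{itemize}
\item We do not know whether the codegree condition in Theorem \ref{thm:main} can be dropped, so that $D$ could be a large constant. In Section \ref{sec:zero} it allows us to take the exponent $L$ to be bounded, and it is the reason why $\eps$ depends on $\gamma$. Without it, the theorem would recover the exact order of the threshold for perfect matchings in \cite{JKV}, and Corollary \ref{cor:jumbled}(i) would hold for all $p$.

\item Let $\cH$ be a $D$-regular $k$-partite $k$-graph with codegrees at most $Dn^{-\gamma}$, such that $\one_{\cH}/D$ is $\alpha$-flat for some $\alpha=o(1)$ tending to zero slowly enough. Lemma \ref{lem:per} shows that $\cH$ has at least $((1-o(1))D/\ee^{k-1})^n$ perfect matchings. This matches the general upper bound of Luria \cite{Lur}.

\item Our results do not decide whether the condition $\beta\le\eps p^{r-1}n$ in Corollary \ref{cor:cliques} is optimal for every $r$, a question raised in \cite{Nen}. It is optimal for $r=3$ by \cite{Alon}, and for $r=4$ by a recent construction of Han, Ihringer and Van Maldeghem \cite{HIV}. Theorem \ref{thm:main} does show that any weaker condition which keeps the copies of $K_r$ mixing, with polynomially small codegrees, will also give a factor.

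\item The proof gives no efficient way of finding the matching. It would be interesting to know whether there is a polynomial-time algorithm under the hypotheses of Theorem \ref{thm:main}.
\end{itemize}

\end{document}
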